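\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\sg}{\varsigma}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ul}{\underline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Supersymmetric Integrals, Cluster Expansions and Multi-Energy Correlations of Random Schr\"odinger Operators}
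\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study disorder averages of products of Green's functions in the Anderson model on $\Z^d$ with a smooth single-site density. Throughout the localized regime, we prove that they have smooth boundary values as soon as the energies that approach the real axis from opposite sides are different. It follows that all correlation measures have smooth densities off the diagonals, that the ac-conductivity is a smooth function of the frequency, and that the local eigenvalue statistics at distinct energies are independent in every dimension. The proof combines norm estimates for oscillatory supersymmetric integrals with a rigidity property of their stationary points.
\end{abstract}

\section{Introduction}

The subject of this paper is the Anderson model on $\ell^2(\Z^d)$, $d\ge1$:
\begin{equation}
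H_\omega=T+\gamma V_\omega\;,\qquad (Tu)(x)=\sum_{y\sim x}u(y)\;,\qquad (V_\omega u)(x)=\omega_xu(x)\;,
\end{equation}
where $\gamma>0$ and the $\omega_x$ are i.i.d.\ with density $\nu$. One averaged Green's function determines the density of states. The conductivity and the joint distribution of several levels require averaged \emph{products} of Green's functions, with energies on both sides of the real axis. Their regularity is much less understood.

A related method is the supersymmetric (SUSY) cluster expansion of Fresta \cite{Fresta}; see \cite{BCKP} for a precursor and \cite{DFS} for a recent extension. There, one averaged Green's function is written as an oscillatory superintegral. At strong disorder the decay of $\hat\nu$ confines the fields, and the integral is estimated in a Grassmann norm. At weak disorder a spectral gap takes over this role. In both cases only clusters attached to the observable contribute, and their sum converges uniformly down to the real axis.

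For energies in opposite half-planes, $\hat\nu$ is evaluated on an indefinite quadratic form and no longer confines the fields. This causes actual singularities. On a cluster of two sites the distance between the two levels is $g=(\gamma^2(\omega_1-\omega_2)^2+4)^{1/2}$, and its density diverges like $(g-2)^{-1/2}$. We show that such singularities become arbitrarily weak on large clusters. An expansion that \emph{starts} from a large cluster therefore converges together with any given number of derivatives.
\medskip

We fix some notation. The volume $\Lambda$ is either $\Z^d$ or a torus $(\Z/L\Z)^d$ of side $L\geq3$. Distances are taken in the sup norm, and $B_k:=[-k,k]^d\cap\Z^d$. We denote by $H_{\omega,\Lambda}$ the Anderson model on $\Lambda$ and set $G_\Lambda(z):=(H_{\omega,\Lambda}-z)^{-1}$. For
\begin{equation*}
z_j=E_j+\ii\sg_j\eta_j\;,\qquad E_j\in\R\;,\quad \sg_j\in\{\pm1\}\;,\quad\eta_j>0\;,
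\end{equation*}
we define
\begin{equation}
\G_\Lambda(\ul x,\ul y;\ul z):=\E\prod_{j=1}^nG_\Lambda(x_j,y_j;z_j)\;,\qquad
\kappa:=\min\big(\{1\}\cup\{|E_i-E_j|:\sg_i\ne\sg_j\}\big)\;.
\end{equation}
Energies in the same half-plane may coincide. The number of eigenvalues of $H_{\omega,\Lambda}$ in $I$ is denoted by $\mathcal N_\Lambda(I)$. We use two hypotheses.
\begin{enumerate}
\item[(H1)] The density $\nu$ is a Schwartz function. This is assumed throughout.
\item[(H2)] The set $\mathcal O\subset\R$ is open, and for each compact $\mathcal B\subset\mathcal O$ there are $s\in(0,1)$ and $C,c>0$ such that
\begin{equation}\label{eq:FM}
\E\,|G_{\Z^d}(x,y;z)|^s\le C\ee^{-c|x-y|}\qquad\text{for }\re z\in\mathcal B,\ \im z\ne0\;.
\end{equation}
This is assumed only in Section \ref{sec:cluster}.
\end{enumerate}
Hypothesis (H1) covers Gaussian disorder and all smooth compactly supported densities. Hypothesis (H2) is the usual fractional-moment description of the localized regime. It holds with $\mathcal O=\R$ when $\gamma$ is large \cite{AM}; see \cite{AWbook} for other regimes.

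\subsection{Results}

In Section \ref{sec:finite} we prove Theorem \ref{thm:finite} and Corollary \ref{cor:wegner}, which hold at any disorder and any energy. Informally, they read as follows.
\medskip

\noindent\textbf{Theorem.}
\textit{Assume (H1), and let $\Lambda$ be a torus of side at least $L_0(n,d)$.
\begin{itemize}
\item[\textbf{(i)}] Uniformly down to the real axis, $|\G_\Lambda|\le C(|\Lambda|/\kappa)^C$.
\item[\textbf{(ii)}] For intervals $I_1,\dots,I_n$ at mutual distance at least $\kappa$,
\begin{equation*}
\E\prod_j\mathcal N_\Lambda(I_j)\le C(|\Lambda|/\kappa)^C\prod_j|I_j|\;.
\end{equation*}
\end{itemize}}

Bounds proportional to $\prod_j|I_j|$ were known for equal or nested intervals \cite{Minami,GV,BHS,CGK}. Aizenman and Warzel \cite{AW09} treated distinct intervals, under a condition on where the corresponding eigenfunctions are localized. No such condition appears in (ii). The two-site example shows that a lower bound on the size of the system is needed.
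\medskip

In Section \ref{sec:cluster} we prove Theorem \ref{thm:main}, Corollaries \ref{cor:corr} and \ref{cor:cond}, and Theorem \ref{thm:poisson}, which concern the localized regime.
\medskip

\noindent\textbf{Theorem.}
\textit{Assume (H1) and (H2), and let all energies lie in $\mathcal O$.
\begin{itemize}
\item[\textbf{(iii)}] The function $\G_{\Z^d}$ has $C^\infty$ boundary values on $\{\kappa>0\}$. The bound in (ii) holds with the optimal volume factor $|\Lambda|^n$.
\item[\textbf{(iv)}] The $n$-point correlation measures, in particular the current-current measure, have $C^\infty$ densities wherever the energies are pairwise distinct. At positive frequencies the conductivity measure has a $C^\infty$ density.
\item[\textbf{(v)}] The rescaled eigenvalue processes at distinct energies converge jointly to independent Poisson processes.
\end{itemize}}

The closest earlier result to (iii) and (iv) is due to Bellissard and Hislop \cite{BH}. For analytic $\nu$ and strong disorder, they proved that the correlation measures have analytic densities where all the differences $|E_i-E_j|$ exceed a multiple of the hopping amplitude. This leaves out the entire low-frequency region. For $n=1$, smoothness in the localized regime is due to Dolai, Krishna and Mallick \cite{DKM}. Klein, Lenoble and M\"uller \cite{KLM} constructed the ac-conductivity as a measure and proved an upper bound of Mott type for its frequency averages. To our knowledge, it was not known at any disorder strength in $d\ge2$ that this measure has a density at low frequencies.

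Poisson statistics at one energy is Minami's theorem \cite{Minami}. Klopp \cite{Klopp} proved independence at distinct energies in $d=1$; see also \cite{Shirley}. In $d\ge2$ he obtained it for energies separated by a constant of the order of the band width, and left the general case open. Statement (v) removes this restriction under (H1).

We do not prove analyticity. Our bounds grow like a non-explicit power of $1/\kappa$, so they do not give Mott's law. The proof uses both the smoothness of $\nu$ and the nearest-neighbour form of $T$.
\medskip

Let us describe the method and its sources. We cut the space of potentials into tiny boxes, and in each box two regimes occur, which resemble those of \cite{Fresta}. Modes far from the energies $E_j$ are weakly disordered and gapped, and we integrate them out. The few resonant modes are strongly disordered. We treat them as in \cite{Fresta}, by a superintegral estimated in Grassmann norm, with the decay supplied by the disorder average. This works unless the SUSY action is nearly stationary. The main new ingredient, Proposition \ref{prop:rigid}, shows that stationarity forces a polynomial relation on the potential in every cube that the fields visit. Finally, we sum over clusters attached to the observables. The Battle-Brydges-Federbush interpolation of \cite{Fresta} starts from small clusters, which are singular here, so we telescope in the cluster size instead.

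The alternative between a good direction and a stationary point is Landau's classical pinch criterion \cite{Landau}. The relevance of linear relations between squared eigenfunctions was recognized in \cite{AW09,Klopp}. Playing localization against finite-volume smoothness is also the strategy of \cite{DKM}.
\medskip

Section \ref{sec:susy} contains the estimate for superintegrals. Section \ref{sec:finite} deals with finite clusters, and Section \ref{sec:cluster} with the expansion and its applications. Two elementary probability bounds are proved in the appendix. From now on we absorb $\gamma$ into $\nu$ and set $\gamma=1$. Constants $C,c>0$ may depend on $d$, $n$, $\nu$, the compact set of energies and the order of differentiation. They never depend on $\Lambda$, $\ul x$, $\ul y$, $\ul\eta$ or $\kappa$.

\section{SUSY formalism}\label{sec:susy}

\subsection{Grassmann norms and superintegrals}

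We follow the conventions of \cite[Section 2]{Fresta}. A supervector with $m$ components is a pair $\Phi=(\phi,\psi)$, where $\phi^-=\phi\in\mathbb C^m$, $\phi^+=\bar\phi$, and $\psi^\pm_1,\dots,\psi^\pm_m$ generate a Grassmann algebra $\mathscr G$. We write $\dd\Phi=\dd\phi\,\dd\psi$, where $\dd\phi$ is $\pi^{-m}$ times Lebesgue measure and $\dd\psi$ is the Berezin integral. The norm $\|f\|_{\mathscr G}$ is the sum of the moduli of the coefficients of $f\in\mathscr G$. It satisfies
\begin{equation}\label{eq:gnorm}
\|fg\|_{\mathscr G}\le\|f\|_{\mathscr G}\|g\|_{\mathscr G}\;,\qquad\Big|\int\dd\psi\,f\Big|\le\|f\|_{\mathscr G}\;.
\end{equation}
If the $m\times m$ matrix $A$ has positive definite Hermitian part, then
\begin{equation}\label{eq:replica}
(A^{-1})_{ab}=\int\dd\Phi\;\ee^{-\phi^+A\phi^--\psi^+A\psi^-}\,\psi^-_a\psi^+_b\;.
\end{equation}
For matrices, $\re A:=(A+A^*)/2$ and $\im A:=(A-A^*)/2\ii$.

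\subsection{The stationary equations}

Apply \eqref{eq:replica} to each of the matrices $\ii\sg_j(H_{\omega,\Lambda}-z_j)$. The average over $\omega_x$ then produces the factor $\hat\nu(\sum_j\sg_j\Phi^+_{j,x}\Phi^-_{j,x})$, which does not decay along the cone $\sum_j\sg_j|\phi_j(x)|^2=0$. Before averaging, the bosonic phase at real energies is $\sum_j\sg_j\phi_j^+(H_{\omega,\Lambda}-E_j)\phi_j^-$. Its critical points in $(\phi,\omega)$ motivate the following definition.

\begin{definition}
Let $\sg\in\{\pm1\}^N$ and $e\in\R^N$, and let $\phi=(\phi^1,\dots,\phi^N)$ be an $\R^N$-valued lattice field. The stationary equations at the site $x$ are
\begin{equation}\label{eq:stat}
(T\phi^a)(x)+(\omega_x-e_a)\phi^a(x)=0\quad(1\le a\le N)\;,\qquad\sum_{a=1}^N\sg_a\,\phi^a(x)^2=0\;.
\end{equation}
We set $\Delta(e):=\prod_{\sg_a>\sg_b}(e_a-e_b)$.
\end{definition}

\subsection{An oscillatory bound}

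The next proposition substitutes for the decay of $\hat\nu$ when the action is not linear in the disorder.

\begin{proposition}\label{prop:osc}
Let $n,M\ge1$ and $K:=nM+1$. Let $X$ be an open subset of a Euclidean space and $D$ a constant real vector field on it. Let $h_j$, $j\in J$, $|J|\le n$, be smooth functions on $X$ with values in square matrices of size at most $M$. Assume that, for some $\beta\in(0,1]$ and $C_0$,
\begin{equation*}
\im h_j<0\;,\qquad\re Dh_j\ge\beta\;,\qquad\|D^lh_j\|\le C_0\quad(0\le l\le K+1)\;.
\end{equation*}
Then, for all $w\in C_c^\infty(X)$ and all indices $a_j,b_j$,
\begin{equation}
\Big|\int\dd\omega\;w\prod_{j\in J}(h_j^{-1})_{a_jb_j}\Big|\le C\beta^{-2K}\sum_{l=0}^K\|D^lw\|_{L^1}\;,
\end{equation}
where $C$ depends only on $n$, $M$ and $C_0$.
\end{proposition}

\begin{proof}
We may assume $J\ne\emptyset$. Apply \eqref{eq:replica} to each $\ii h_j$. Up to a phase, the integral equals $\int\dd\phi\int\dd\omega\,wf\,\ee^{-\ii S}$, where
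\begin{equation*}
S:=\sum_j\phi_j^+h_j\phi_j^-\;,\qquad f:=\prod_j\int\dd\psi_j\,\ee^{-\ii\psi_j^+h_j\psi_j^-}\psi^-_{j,a_j}\psi^+_{j,b_j}\;.
\end{equation*}
Fubini's theorem applies because $\im h_j$ is uniformly negative on the support of $w$. Since $\|\psi_j^+(D^lh_j)\psi_j^-\|_{\mathscr G}\le M^2C_0$, the bounds \eqref{eq:gnorm} give $|D^lf|\le C$ for $l\le K$. Moreover,
\begin{equation*}
|\ee^{-\ii S}|\le1\;,\qquad|DS|\ge\beta|\phi|^2\;,\qquad|D^lS|\le C_0|\phi|^2\;.
\end{equation*}
The region $|\phi|\le1$ thus contributes at most $C\|w\|_{L^1}$.

For $|\phi|>1$ we integrate by parts $K$ times in $\omega$, using $\ee^{-\ii S}=\ii(DS)^{-1}D\ee^{-\ii S}$. Each resulting term consists of some $D^l(wf)$ with $l\le K$, of $q\le K$ derivatives of $S$, and of the factor $(DS)^{-K-q}$. Hence the $\omega$-integral is at most $C\beta^{-2K}|\phi|^{-2K}\sum_{l\le K}\|D^lw\|_{L^1}$. This is integrable in $\phi$, whose real dimension is at most $2nM<2K$.
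\end{proof}

\section{Finite clusters at any disorder}\label{sec:finite}

In this section $\Lambda$ is a torus of side $L$, and $\mathcal B\subset\R$ is an arbitrary compact set. We first state the results.

\begin{theorem}\label{thm:finite}
For every $n$ there is $L_0(n,d)$ such that, if $L\ge L_0(n,d)$, $E_1,\dots,E_n\in\mathcal B$ and $\kappa>0$, then
\begin{equation}\label{eq:finite}
|\G_\Lambda(\ul x,\ul y;\ul z)|\le C\,(|\Lambda|/\kappa)^C\;,
\end{equation}
uniformly in $\ul x$, $\ul y$ and $\eta_1,\dots,\eta_n>0$.
\end{theorem}

We take $L_0$ increasing in $n$.

\begin{remark}\label{rmk:der}
Since $\partial_z^kG_\Lambda=k!\,G_\Lambda^{k+1}$, a derivative $\partial_{\ul z}^\alpha\G_\Lambda$ is a sum of at most $C|\Lambda|^{|\alpha|}$ averaged products of $n+|\alpha|$ Green's functions, with the same $\kappa$. Hence \eqref{eq:finite} also holds for $\partial_{\ul z}^\alpha\G_\Lambda$ when $L\ge L_0(n+|\alpha|,d)$.
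\end{remark}

\begin{corollary}\label{cor:wegner}
If $L\ge L_0(n,d)$ and the intervals $I_1,\dots,I_n\subset\mathcal B$ have mutual distances at least $\kappa\in(0,1]$, then
\begin{equation*}
\E\prod_j\mathcal N_\Lambda(I_j)\le C(|\Lambda|/\kappa)^C\prod_j|I_j|\;.
\end{equation*}
\end{corollary}

\begin{proof}
By Lemma \ref{lem:many}, the endpoints are almost surely not eigenvalues. Stone's formula and Fatou's lemma give
\begin{equation}\label{eq:stone}
\E\prod_j\mathcal N_\Lambda(I_j)\le\liminf_{\eta\to0^+}\;\pi^{-n}\int_{I_1\times\dots\times I_n}\dd\ul E\;\,\E\prod_j\Tr\im G_\Lambda(E_j+\ii\eta)\;.
\end{equation}
Write $\im G_\Lambda(z)=(G_\Lambda(z)-G_\Lambda(\bar z))/2\ii$ and apply \eqref{eq:finite}.
\end{proof}

Theorem \ref{thm:finite} rests on two propositions about the stationary equations. The first is deterministic and imposes no boundary condition.

\begin{proposition}[Rigidity]\label{prop:rigid}
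For every $N$ there is $r=r(N,d)$ with the following property. For every $\sg\in\{\pm1\}^N$ there is a non-zero polynomial $Q$ on $\R^{B_r}$ such that $Q(\omega)=0$ whenever there exist $e\in\R^N$ and $\phi:B_{r+1}\to\R^N$ that solve \eqref{eq:stat} at all $x\in B_r$ and satisfy $\Delta(e)\ne0$ and $\phi(0)\ne0$.
\end{proposition}

\begin{proof}
By the Tarski--Seidenberg theorem, the set of $\omega$ for which such a pair $(e,\phi)$ exists is semialgebraic. If its interior is empty, it lies in the zero set of a non-zero polynomial \cite[Chapter 2]{BCR}. We assume that its interior is non-empty and derive a contradiction for large $r$.

A semialgebraic surjection has a semialgebraic section, and a semialgebraic map on an open set is $C^1$ on a dense open subset \cite[Chapters 6 and 7]{vdD}. So there is a $C^1$ family of solutions $\omega\mapsto(e,\phi)$ on a non-empty open set $\mathcal U\subset\R^{B_r}$. Define
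\begin{equation*}
q_l(x):=\sum_a\sg_a\,e_a^l\,\phi^a(x)^2\;,\qquad 0\le l\le N\;.
\end{equation*}
After shrinking $\mathcal U$, each of the finitely many continuous functions $|\phi(x)|^2$ and $q_l(x)$ vanishes either identically or nowhere on $\mathcal U$. Set $S_k:=\{x\in B_k:\phi(x)\ne0\}$ and $s_k:=|S_k|$. We fix $\omega\in\mathcal U$ and $1\le k\le r$.
\smallskip

\emph{Step 1: extreme points.} For each of the $2d$ lattice unit vectors $\mathbf n$, choose a lexicographic order on $\Z^d$ that compares $x\cdot\mathbf n$ first. Let $u\ne0$ be a finitely supported $\R^N$-valued field, and let $y$ be the largest point of its support. Then, whatever the values of $\omega$ on $\Z^d$:
\begin{itemize}
\item[$(*)$] The field $\big((T+\omega-e_a)u^a\big)_a$ equals $u(y)$ at $y+\mathbf n$ and vanishes at all larger points.
\end{itemize}
Indeed, if $x\ge y+\mathbf n$, then $x$ and all its neighbours other than $x-\mathbf n$ are larger than $y$, while $x-\mathbf n\ge y$.

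In particular, $\phi$ cannot vanish on $B_{k+1}\setminus B_{k-1}$. Otherwise $\mathbf 1_{B_{k-1}}\phi$ would be a non-zero finitely supported solution on $\Z^d$. Thus
\begin{equation}\label{eq:shell}
s_{k+1}-s_{k-1}\ge1\;.
\end{equation}

\emph{Step 2: finitely supported variations.} Let $\mathcal V$ be the space of directions $v$, supported in $S_k$, such that $\partial_ve=0$ and $\partial_v\phi=0$ on $S_{k+1}\setminus S_{k-1}$. Then
\begin{equation*}
\dim\mathcal V\ge s_k-\Theta\;,\qquad\Theta:=N(1+s_{k+1}-s_{k-1})\;.
\end{equation*}
Outside $S_{r+1}$ the field $\phi$ vanishes identically on $\mathcal U$, hence so does $\partial_v\phi$. For $v\in\mathcal V$, the field $u:=\mathbf 1_{B_{k-1}}\partial_v\phi$ is therefore supported in $S_{k-1}$ and agrees with $\partial_v\phi$ on $B_{k+1}$. Differentiating \eqref{eq:stat}, we obtain
\begin{equation}\label{eq:lin}
(T+\omega-e_a)u^a=-v\phi^a\qquad\text{on }\Z^d\;,
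\end{equation}
both sides being zero outside $B_k$.

Call $x$ an $\mathbf n$-pivot if it is the largest point of the support of some non-zero $v\in\mathcal V$. By Gaussian elimination there are exactly $\dim\mathcal V$ such points. So all but at most $2d\,\Theta$ points of $S_k$ are pivots for every $\mathbf n$.

Let $x$ be an $\mathbf n$-pivot, with direction $v$. Since $\phi\neq0$ on $S_k$, the supports of $v$ and $v\phi$ coincide. Then $(*)$ and \eqref{eq:lin} give
\begin{equation*}
u(x-\mathbf n)=-v(x)\phi(x)\ne0\;,\qquad x-\mathbf n\in S_{k-1}\;.
\end{equation*}
If $q_l(x-\mathbf n)=0$, then also $\partial_vq_l(x-\mathbf n)=0$. As $\partial_ve=0$, this means
\begin{equation}\label{eq:bond}
\sum_a\sg_a\,e_a^l\,\phi^a(x-\mathbf n)\,\phi^a(x)=0\;.
\end{equation}

\emph{Step 3: induction on $l$.} Let $Z_l:=\{x\in S_k:q_l(x)\ne0\}$. By \eqref{eq:stat}, $Z_0=\emptyset$. Multiplying the $a$-th equation at $x$ by $\sg_ae_a^l\phi^a(x)$ and summing over $a$, we find
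\begin{equation*}
q_{l+1}(x)=\omega_x\,q_l(x)+\sum_{\mathbf n}\sum_a\sg_a\,e_a^l\,\phi^a(x-\mathbf n)\,\phi^a(x)\;.
\end{equation*}
By \eqref{eq:bond}, the right-hand side vanishes if $x$ is a pivot for every $\mathbf n$ and neither $x$ nor any of its neighbours is in $Z_l$. Hence $|Z_{l+1}|\le2d\,\Theta+(2d+1)|Z_l|$, and so $|Z_l|\le(2d+1)^l\Theta$.

Since $\Delta(e)\ne0$, there is a polynomial $\sum_{l<N}c_lt^l$ that takes the value $\sg_a$ at $t=e_a$ for all $a$. Then $\sum_{l<N}c_lq_l(x)=|\phi(x)|^2$, so that $S_k=\bigcup_{l<N}Z_l$. Together with \eqref{eq:shell}, this yields
\begin{equation*}
s_{k-1}\le s_k\le A\,(s_{k+1}-s_{k-1})\;,\qquad A:=2N^2(2d+1)^N\;.
\end{equation*}
This holds for all $1\le k\le r$, and $s_0=1$. Therefore $(1+A^{-1})^{\lfloor r/2\rfloor}\le(2r+3)^d$, which is false for large $r$.
\end{proof}

Next we show that approximate solutions on a large torus are very unlikely.

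\begin{proposition}\label{prop:prob}
Let $\sg\in\{\pm1\}^N$ and $e\in\mathcal B^N$, with $|e_a-e_b|\ge\kappa$ whenever $\sg_a\ne\sg_b$, where $\kappa\in(0,1]$. Let $\mathcal L(\eps)$ be the event that there is $\phi:\Lambda\to\R^N$ with $\sum_x|\phi(x)|^2=1$ for which all left-hand sides in \eqref{eq:stat}, at all $x\in\Lambda$, have modulus at most $\eps$. For every $p\geq1$ there is $L_1(N,p,d)$ such that
\begin{equation*}
\mathbb P(\mathcal L(\eps))\le C(|\Lambda|/\kappa)^C\,\eps^p\qquad\text{for all }L\ge L_1\text{ and }\eps>0\;.
\end{equation*}
Here $C$ depends also on $N$ and $p$.
\end{proposition}

\begin{proof}
Let $r$ and $Q$ be as in Proposition \ref{prop:rigid}, and let $f_1,f_2,\dots$ be the polynomials in $(\omega,e,\phi)$ on the left-hand sides of \eqref{eq:stat}, for $x\in B_r$. The polynomial $g:=\Delta(e)|\phi(0)|^2Q(\omega)$ vanishes on their common real zero set. By the real Nullstellensatz \cite[Section 4.1]{BCR}, there is $k\ge1$ such that $g^{2k}$ plus a sum of squares lies in the ideal generated by the $f_i$. Consequently, if $|\phi|\le1$ and $|\omega|\le W$ pointwise, $W\ge1$, and $e\in\mathcal B^N$, then
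\begin{equation}\label{eq:loj}
|g|^{2k}\le CW^C\max_i|f_i|\;.
\end{equation}
By Lemma \ref{lem:sub}, $\mathbb P(|Q|\le\tau)\le C\tau^b$ for some $b>0$. The numbers $r,k,b$ do not depend on $p$. We set
\begin{equation*}
m:=\lceil4kp/b\rceil\;,\qquad I:=m(2r+3)\;,\qquad L_1:=2I\;,\qquad W:=\eps^{-\vartheta}\;,
\end{equation*}
with $0<\vartheta\le1/(2I)$ to be chosen. We may assume $\eps\le c/|\Lambda|$ for a small $c$, since otherwise the claim is trivial. By (H1), $\mathbb P(\max_x|\omega_x|>W)\le C|\Lambda|\eps^p$.

Suppose that $\max_x|\omega_x|\le W$ and that $\mathcal L(\eps)$ occurs. There are $a$ and $x_0$ with $|\phi^a(x_0)|\ge(N|\Lambda|)^{-1/2}$. Let $\mathbf n$ be the first coordinate vector. If $|\phi^a(x)|\ge2\eps$, the approximate equation at $x+\mathbf n$ provides a site $x'$ with
\begin{equation*}
(x'-x)\cdot\mathbf n\in\{1,2\}\;,\qquad|\phi^a(x')|\ge(CW)^{-1}|\phi^a(x)|\;.
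\end{equation*}
Our conditions on $\vartheta$ and $\eps$ ensure that $(CW)^{-I}(N|\Lambda|)^{-1/2}\ge2\eps$, so this step can be repeated $I$ times starting from $x_0$. Keeping every $(2r+3)$-th site, we obtain $m$ sites $y_i$ with
\begin{equation*}
|\phi(y_i)|^2\ge(CW)^{-2I}(N|\Lambda|)^{-1}\;.
\end{equation*}
The cubes $y_i+B_{r+1}$ are disjoint in $\Lambda$, because $L\ge2I$.

Apply \eqref{eq:loj} in each of these cubes, and use $|\Delta(e)|\ge\kappa^{N^2}$. For $\vartheta$ small enough,
\begin{equation*}
\big|Q(\omega|_{y_i+B_r})\big|^{2k}\le C(|\Lambda|/\kappa)^CW^C\eps\le C(|\Lambda|/\kappa)^C\eps^{1/2}\;,\qquad1\le i\le m\;.
\end{equation*}
For fixed disjoint cubes these $m$ events are independent, and each has probability at most $C(|\Lambda|/\kappa)^C\eps^{b/4k}$. There are at most $|\Lambda|^m$ choices of the cubes, and $mb/4k\ge p$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:finite}}

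We shall prove that for every $n$, and for $L$ large depending on $n$ and $d$,
\begin{equation}\label{eq:half}
|\G_\Lambda(\ul x,\ul y;\ul z)|\le C(|\Lambda|/\kappa)^C\,\eta^{-(n+1)/2}\qquad\text{if }0<\eta\le\min(1,\eta_1,\dots,\eta_n)\;.
\end{equation}
This implies the theorem. Indeed, let $F(\tau):=\G_\Lambda(\ul x,\ul y;\ul z+\ii\tau\ul\sg)$ and $k:=n+2$. As in Remark \ref{rmk:der}, the bound \eqref{eq:half} for $n+k$ factors gives $|F^{(k)}(\tau)|\le C(|\Lambda|/\kappa)^C\tau^{-n-3/2}$ on $(0,1]$. Also $|F^{(l)}(1)|\le C$, because $\|G_\Lambda(z)\|\le|\im z|^{-1}$. By Taylor's formula,
\begin{equation*}
|F(0)|\le\sum_{l<k}|F^{(l)}(1)|+\int_0^1\tau^{n+1}|F^{(k)}(\tau)|\,\dd\tau\le C(|\Lambda|/\kappa)^C\;.
\end{equation*}
To prove \eqref{eq:half}, we fix
\begin{equation*}
M:=2n\;,\quad K:=nM+1\;,\quad\delta:=\eta^{1/2}\;,\quad\eps:=\delta^{1/(4K)}\;,\quad\lambda:=\delta\eps/8\;.
\end{equation*}

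\emph{Step 1: good potentials.} For $\bar\omega\in\R^\Lambda$, let $P_j$ be the spectral projection of $H_{\bar\omega,\Lambda}$ onto $[E_j-\delta,E_j+\delta]$. Let $\mathcal K\subset\R^\Lambda$ be the convex hull of the functions $x\mapsto\sg_j\varphi(x)^2$, where $1\le j\le n$ and $\varphi\in\Ran P_j$ is a real unit vector. We call $\bar\omega$ \emph{good} if all $P_j$ have rank at most $M$ and all $q\in\mathcal K$ have $\|q\|_2>\eps$. Good potentials form a Borel set $\mathcal G$.

Let $\bar\omega$ be good, and let $v$ be the unit vector in the direction of the point of $\mathcal K$ closest to the origin. (If $\mathcal K$ is empty, set $v=0$.) By convexity, $\langle v,q\rangle\ge\eps$ on $\mathcal K$. Regarding $v$ as a multiplication operator, and using that $P_j$ and $v$ are real, we get
\begin{equation}\label{eq:dir}
\|v\|\le1\;,\qquad\sg_jP_jvP_j\ge\eps P_j\qquad(1\le j\le n)\;.
\end{equation}

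Take a smooth probability density $\theta_0$ supported in $(-1,1)$, and set
\begin{equation*}
\theta(\omega):=\prod_x\lambda^{-1}\theta_0(\omega_x/\lambda)\;,\qquad\chi:=\theta*\mathbf 1_{\mathcal G}\;.
\end{equation*}
We split the average that defines $\G_\Lambda$ by inserting $1=\chi+(1-\chi)$.
\smallskip

\emph{Step 2: the bad part.} If $\chi(\omega)\ne1$, there is $\bar\omega\notin\mathcal G$ with $\|\omega-\bar\omega\|_\infty\le\lambda\le\delta$. There are two cases.

If some $P_j$ has rank larger than $M$, then $H_{\omega,\Lambda}$ has more than $M$ eigenvalues in $[E_j-2\delta,E_j+2\delta]$. By Lemma \ref{lem:many}, this has probability at most $C|\Lambda|^C\delta^{2n}$.

Otherwise some $q\in\mathcal K$ has $\|q\|_2\le\eps$. We can write $q(x)=\sum_j\sg_j\Gamma_j(x,x)$, with real matrices $\Gamma_j=P_j\Gamma_jP_j\ge0$ whose traces add up to one. Diagonalizing, $\Gamma_j=\sum_{i=1}^M|\phi^{j,i}\rangle\langle\phi^{j,i}|$ with real, possibly zero, $\phi^{j,i}\in\Ran P_j$. These vectors satisfy $\|(H_{\omega,\Lambda}-E_j)\phi^{j,i}\|_2\le2\delta\le2\eps$. Hence $\omega\in\mathcal L(2\eps)$, with $N=nM$ and each pair $(E_j,\sg_j)$ repeated $M$ times. Proposition \ref{prop:prob} with $p=8Kn$ bounds the probability of this event by $C(|\Lambda|/\kappa)^C\delta^{2n}$.

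The product of the Green's functions is at most $\eta^{-n}=\delta^{-2n}$ in modulus. So the bad part is at most $C(|\Lambda|/\kappa)^C$.
\smallskip

\emph{Step 3: the gapped modes.} The good part equals $\int_{\mathcal G}\dd\bar\omega\;\mathcal I(\bar\omega)$, where
\begin{equation*}
\mathcal I(\bar\omega):=\int\dd\omega\;w_{\bar\omega}(\omega)\prod_jG_\Lambda(x_j,y_j;z_j)\;,\qquad w_{\bar\omega}(\omega):=\theta(\omega-\bar\omega)\prod_x\nu(\omega_x)\;.
\end{equation*}
Fix $\bar\omega\in\mathcal G$, take $v$ as in \eqref{eq:dir}, and let $X:=\{\|\omega-\bar\omega\|_\infty<\lambda\}$ and $D:=\lambda\partial_v$. For a given $j$, set
\begin{equation*}
A:=\sg_j(H_{\omega,\Lambda}-z_j)=\sg_j(H_{\omega,\Lambda}-E_j)-\ii\eta_j\;.
\end{equation*}
Let $P:=P_j$ if $\eta_j\le\delta$, and $P:=0$ otherwise. Write $P^\perp:=1-P$. On $X$, the operator $P^\perp AP^\perp$ has an inverse $R$ on $\Ran P^\perp$, which we extend by zero, and
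\begin{equation*}
\|R\|\le2/\delta\;,\qquad\|PAP^\perp\|,\ \|P^\perp AP\|\le\lambda\;.
\end{equation*}
The Schur complement formula reads
\begin{equation}\label{eq:schur}
\sg_jG_\Lambda(z_j)=A^{-1}=\delta^{-1}\big(\delta R+U\,h_j^{-1}\,U'\big)\;,
\end{equation}
where $U:=P-RAP$, $U':=P-PAR$, and $h_j:=\delta^{-1}P(A-ARA)P$ acts on $\Ran P$. With $DA=\lambda\sg_jv$, direct differentiation gives
\begin{gather*}
DR=-R(DA)R\;,\qquad DU=-R(DA)U\;,\qquad DU'=-U'(DA)R\;,\\
Dh_j=\delta^{-1}U'(DA)U\;.
\end{gather*}
Also $\|h_j\|\le3$, while $\|U-P\|$ and $\|U'-P\|$ are at most $2\lambda/\delta=\eps/4$. Therefore $\delta R$, $U$, $U'$, $h_j$ and their $D$-derivatives up to order $K+1$ are bounded in norm by a constant depending only on $n$. By \eqref{eq:dir},
\begin{equation*}
\re Dh_j\ge\frac\lambda\delta\Big(\eps-\frac\eps2-\frac{\eps^2}{16}\Big)\ge\frac{\eps^2}{32}\;.
\end{equation*}
Finally, $h_j^{-1}=\delta PA^{-1}P$ has positive imaginary part on $\Ran P$, so $\im h_j<0$.
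\smallskip

\emph{Step 4: the resonant modes.} Insert \eqref{eq:schur} into $\mathcal I(\bar\omega)$, and expand in orthonormal bases of the spaces $\Ran P_j$. We obtain $\delta^{-n}$ times a sum of at most $(1+M^2)^n$ integrals of the type in Proposition \ref{prop:osc}, with $\beta=\eps^2/32$. In each of them, $w$ is $w_{\bar\omega}$ multiplied by matrix elements of the operators $\delta R$, $U$, $U'$. Hence
\begin{equation*}
|\mathcal I(\bar\omega)|\le C\delta^{-n}\eps^{-4K}\sum_{l=0}^K\;\sum_{u_1,\dots,u_l\in\Lambda}\lambda^l\,\big\|\partial_{\omega_{u_1}}\cdots\partial_{\omega_{u_l}}w_{\bar\omega}\big\|_{L^1}\;.
\end{equation*}
The right-hand side no longer involves $v$. Integrate it over all $\bar\omega\in\R^\Lambda$ and use the Leibniz rule. Each derivative on $\theta$ costs $C/\lambda$, and the derivatives of $\nu$ are integrable by (H1). So each term of the double sum contributes at most $C$. The good part is thus at most
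\begin{equation*}
C|\Lambda|^K\delta^{-n}\eps^{-4K}=C|\Lambda|^K\eta^{-(n+1)/2}\;,
\end{equation*}
and \eqref{eq:half} follows. \qed

\section{Cluster expansion in the localized regime}\label{sec:cluster}

In this section we assume (H2), and $\mathcal B$ is a compact subset of $\mathcal O$. The main result is the following.

\begin{theorem}\label{thm:main}
Let $n\ge1$ and let $\alpha$ be a multi-index. Let $\Lambda$ be $\Z^d$, or a torus of side at least $L_0(n+|\alpha|+1,d)$. If $E_1,\dots,E_n\in\mathcal B$ and $\kappa>0$, then
\begin{equation}\label{eq:main}
|\partial_{\ul z}^\alpha\G_\Lambda(\ul x,\ul y;\ul z)|\le C\kappa^{-C}\,\ee^{-c\max_j|x_j-y_j|}\;,
\end{equation}
uniformly in $\Lambda$ and in $\eta_1,\dots,\eta_n>0$. In particular, $\G_{\Z^d}$ extends smoothly up to $\ul\eta=0$ on $\{\ul E\in\mathcal O^n:\kappa>0\}$.
\end{theorem}

\begin{remark}
Inserting \eqref{eq:main} into \eqref{eq:stone} gives
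\begin{equation*}
\E\prod_j\mathcal N_\Lambda(I_j)\le C\kappa^{-C}|\Lambda|^n\prod_j|I_j|
\end{equation*}
on large tori, for intervals in $\mathcal B$ at mutual distance at least $\kappa\in(0,1]$.
\end{remark}

\begin{corollary}[Correlation measures]\label{cor:corr}
Let $A_1,\dots,A_n$ be deterministic, translation-invariant operators of finite range. There is a $C^\infty$ function $k$ on $\{\ul E\in\mathcal O^n:E_i\ne E_j\text{ for }i\ne j\}$ such that
\begin{equation*}
\E\,\langle\delta_0,f_1(H_\omega)A_1\cdots f_n(H_\omega)A_n\,\delta_0\rangle=\int\dd\ul E\;k(\ul E)\prod_jf_j(E_j)
\end{equation*}
for all $f_1,\dots,f_n\in C_c(\mathcal O)$ with pairwise disjoint supports.
\end{corollary}

\begin{proof}
With $x_1=x_{n+1}=0$, we have
\begin{equation*}
\E\,\langle\delta_0,G_{\Z^d}(z_1)A_1\cdots G_{\Z^d}(z_n)A_n\delta_0\rangle=\sum_{x_2,\dots,x_n}\sum_{\ul y}\G_{\Z^d}(\ul x,\ul y;\ul z)\prod_jA_j(y_j,x_{j+1})\;.
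\end{equation*}
The exchange of sum and expectation is justified by \eqref{eq:FM} and $\|G_{\Z^d}(z_j)\|\le\eta_j^{-1}$. By \eqref{eq:main}, the series and all its derivatives converge uniformly down to the real axis, locally on $\{\kappa>0\}$. Denote its boundary value by $F_{\ul\sg}(\ul E)$. As $\eta\to0^+$, the operator $\pi^{-1}\int f_j(E)\im G_{\Z^d}(E+\ii\eta)\,\dd E$ converges in norm to $f_j(H_\omega)$. So the claim holds with $k=(2\pi\ii)^{-n}\sum_{\ul\sg}\sg_1\cdots\sg_nF_{\ul\sg}$.
\end{proof}

Let $\dot X:=\ii[T,X_1]$ be the velocity in the first coordinate direction. The choice $n=2$, $A_1=A_2=\dot X$ defines the current-current correlation measure $\mathfrak m$, a finite positive measure on $\R^2$ \cite{BH}. At zero temperature and Fermi energy $E_F$, the conductivity measure of \cite{KLM} is given on positive frequencies, up to normalization, by
\begin{equation*}
\Sigma_{E_F}(I)=\pi\int_{E\le E_F<E'}\frac{\mathbf 1_I(E'-E)}{E'-E}\;\mathfrak m(\dd E,\dd E')\;,\qquad I\subset(0,\infty)\;.
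\end{equation*}
By Corollary \ref{cor:corr}, $\mathfrak m$ has a smooth density $k$ on $\mathcal O^2$ off the diagonal. The change of variables $E'=E+\Omega$ gives the next statement.

\begin{corollary}[ac-conductivity]\label{cor:cond}
If $(E_F-\Omega_0,E_F+\Omega_0)\subset\mathcal O$, then $\Sigma_{E_F}$ is absolutely continuous on $(0,\Omega_0)$, with the $C^\infty$ density
\begin{equation*}
\sigma(\Omega)=\frac\pi\Omega\int_{E_F-\Omega}^{E_F}k(E,E+\Omega)\,\dd E\;.
\end{equation*}
At strong disorder this holds for all Fermi energies and all $\Omega>0$.
\end{corollary}

Our last result concerns eigenvalue statistics. By Theorem \ref{thm:main} with $n=1$, the density of states $\rho(E):=\pi^{-1}\im\E\,G_{\Z^d}(0,0;E+\ii0)$ is smooth on $\mathcal O$.

\begin{theorem}[Independence at distinct energies]\label{thm:poisson}
Let $E_1,\dots,E_n\in\mathcal O$ be distinct, and let $\Lambda$ be the torus of side $L$. As $L\to\infty$, the point processes
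\begin{equation*}
\xi_j:=\sum_{E\in\operatorname{spec}H_{\omega,\Lambda}}\delta_{|\Lambda|(E-E_j)}\;,\qquad1\le j\le n\;,
\end{equation*}
with eigenvalues counted with multiplicity, converge jointly in law to independent Poisson processes with intensities $\rho(E_j)$.
\end{theorem}

Localization enters the proofs through the following standard comparison.

\begin{lemma}\label{lem:comp}
Let $\ell\ge1$, $\re z\in\mathcal B$ and $0<\eta\le\min(1,|\im z|)$. Let each of $\Lambda,\Lambda'$ be $\Z^d$ or a torus of side at least $2\ell+3$. Identify a cube $x+B_{\ell+1}$ in the two volumes, and suppose that their potentials agree there. Then
\begin{align*}
\E\,|G_\Lambda(x,y;z)|&\le C\eta^{-2}\ee^{-c\ell}&&\text{if }|x-y|>\ell\;,\\
\E\,|G_\Lambda(x,y;z)-G_{\Lambda'}(x,y;z)|&\le C\eta^{-2}\ee^{-c\ell}&&\text{if }|x-y|\le\ell\;.
\end{align*}
\end{lemma}

\begin{proof}
Extend the potential of the cube to an i.i.d.\ potential on $\Z^d$, and let $g:=\mathbf 1_{x+B_\ell}G_{\Z^d}(z)\delta_x$. Regarding $g$ as a vector on $\Lambda$, we have
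\begin{equation*}
\|(H_{\omega,\Lambda}-z)g-\delta_x\|_2\le C\sum_{\ell\le|u-x|\le\ell+1}|G_{\Z^d}(u,x;z)|\;.
\end{equation*}
Since $|G_{\Z^d}|\le\eta^{s-1}|G_{\Z^d}|^s$, \eqref{eq:FM} gives $\E\|G_\Lambda(z)\delta_x-g\|_2\le C\eta^{-2}\ee^{-c\ell}$. The same holds for $\Lambda'$, with the same $g$. Both claims follow, because Green's functions are symmetric.
\end{proof}

We now define the expansion. Fix $\ul x,\ul y$ and let $\ell_*:=\max_j|x_j-y_j|$. For each integer $\ell\ge2$ we define an approximation $\G^{(\ell)}$ to $\G_\Lambda$.
\begin{itemize}
\item If $\ell<\ell_*$, set $\G^{(\ell)}:=0$.
\item If $\ell\ge\ell_*$ and $\Lambda$ is a torus of side at most $n(2\ell+3)$, set $\G^{(\ell)}:=\G_\Lambda$.
\item Otherwise, start from the cubes $x_j+B_{\ell+1}$. As long as two cubes intersect, replace them by a cube that contains both and whose side is at most the sum of their sides. We end with disjoint cubes $Y$, the \emph{clusters}, with sides between $2\ell+3$ and $n(2\ell+3)$. Give each cluster periodic boundary conditions, and set
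\begin{equation*}
\G^{(\ell)}:=\prod_Y\;\E\prod_{j:\,x_j\in Y}G_Y(x_j,y_j;z_j)\;.
\end{equation*}
\end{itemize}
As in \cite{Fresta}, every cluster contains an observable, and there are no vacuum terms.

\begin{proposition}[Cluster expansion]\label{prop:exp}
Under the assumptions of Theorem \ref{thm:main}, let $\ell_0:=\max(2,L_0(n+|\alpha|+1,d))$. Then
\begin{equation}\label{eq:exp}
\G_\Lambda=\G^{(\ell_0)}+\sum_{\ell\ge\ell_0}g_\ell\;,\qquad g_\ell:=\G^{(\ell+1)}-\G^{(\ell)}\;,
\end{equation}
and $|\partial_{\ul z}^\alpha g_\ell|\le C\kappa^{-C}\ee^{-c\ell}$, uniformly in $\eta_1,\dots,\eta_n>0$.
\end{proposition}

\begin{proof}
We combine two bounds. By Theorem \ref{thm:finite} and Remark \ref{rmk:der}, for $\ell\geq\ell_0$ and $|\alpha'|\le|\alpha|+1$,
\begin{equation}\label{eq:b1}
|\partial_{\ul z}^{\alpha'}\G^{(\ell)}|\le C(\ell/\kappa)^C\;.
\end{equation}
On the other hand, if $0<\eta\le\min(1,\eta_1,\dots,\eta_n)$, then
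\begin{equation}\label{eq:b2}
|\partial_{\ul z}^\alpha(\G_\Lambda-\G^{(\ell)})|\le C\eta^{-C_1}\ee^{-c_1\ell}
\end{equation}
for some $C_1,c_1>0$. To see this, consider first $\alpha=0$. If $\ell<\ell_*$, apply the first bound of Lemma \ref{lem:comp}, with $\ell-1$ in place of $\ell$, to a factor with $|x_j-y_j|=\ell_*$. Bound the other factors by $\eta^{-1}$. In the third case of the definition, replace the factors $G_\Lambda$ by $G_Y$ one at a time, using the second bound of the lemma. The resulting average factorizes because the clusters are disjoint. The case of general $\alpha$ follows from Cauchy's estimate on discs of radius $c\eta$, after enlarging $\mathcal B$ slightly within $\mathcal O$.

The bound \eqref{eq:b2} proves \eqref{eq:exp}. For $0<\tau\le1$, we compare $\partial_{\ul z}^\alpha g_\ell$ at $\ul z$ and at $\ul z+\ii\tau\ul\sg$. We use \eqref{eq:b1} along the segment and \eqref{eq:b2} at its endpoint, and obtain
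\begin{equation*}
|\partial_{\ul z}^\alpha g_\ell(\ul z)|\le C\tau(\ell/\kappa)^C+C\tau^{-C_1}\ee^{-c_1\ell}\;.
\end{equation*}
Now choose $\tau=\ee^{-c_1\ell/(C_1+1)}$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:main}}

In \eqref{eq:exp}, the term $g_\ell$ vanishes for $\ell+1<\ell_*$. The first term vanishes unless $\ell_*\le\ell_0$, and it obeys \eqref{eq:b1}. Summing the bounds of Proposition \ref{prop:exp} gives \eqref{eq:main}. For $\Lambda=\Z^d$ this holds for every $\alpha$. Hence all derivatives are locally Lipschitz up to $\ul\eta=0$, and they extend continuously. \qed

\subsection*{Proof of Theorem \ref{thm:poisson}}

We use Minami's reduction to independent blocks \cite{Minami}; the new input is Corollary \ref{cor:wegner}. Let $\ell:=\lceil(\ln L)^3\rceil$. Place $\lfloor L/\ell\rfloor^d$ disjoint cubes $Y$ of side $\ell$ in $\Lambda$, each with periodic boundary conditions. Define $\xi_{j,Y}$ from the eigenvalues of $H_{\omega,Y}$, with the same scale $|\Lambda|$, and set $\tilde\xi_j:=\sum_Y\xi_{j,Y}$.

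In any volume, integration over $\omega_x$ gives the Wegner bound
\begin{equation*}
\E\im G(x,x;z)\le\pi\|\nu\|_\infty\;,\qquad\im z>0\;.
\end{equation*}
Hence $\E\,\xi_j(|f|)$ and $\E\,\tilde\xi_j(|f|)$ are at most $\|\nu\|_\infty\|f\|_{L^1}$, and $\E\,\xi_{j,Y}(|f|)\le C\ell^d|\Lambda|^{-1}\|f\|_{L^1}$. We claim that, for every $f\in L^1(\R)$,
\begin{equation}\label{eq:blocks}
\E\,|\xi_j(f)-\tilde\xi_j(f)|\to0\;,\qquad\E\,\xi_j(f)\to\rho(E_j)\int f\;.
\end{equation}
It suffices to consider $f(t)=\im(t-\zeta)^{-1}$ with $\im\zeta>0$, since these functions span a dense subspace of $L^1(\R)$. For such $f$,
\begin{equation*}
\xi_j(f)=|\Lambda|^{-1}\sum_{x\in\Lambda}\im G_\Lambda(x,x;E_j+\zeta/|\Lambda|)\;,
\end{equation*}
and similarly for $\tilde\xi_j(f)$. If $x$ lies at depth more than $(\ln L)^2$ in a cube $Y$, Lemma \ref{lem:comp} replaces $G_\Lambda$ by $G_Y$ with mean error $C|\Lambda|^2\ee^{-c(\ln L)^2}$. The other sites form a vanishing fraction of $\Lambda$, and the Wegner bound controls them. This proves the first limit. The second follows from the same lemma with $\Lambda'=\Z^d$ and from the continuity of $\E\,G_{\Z^d}(0,0;z)$ up to the real axis.

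Now let $0\le f_j\in C_c(\R)$. Each $f_j$ involves only the eigenvalues in a window of width $C/|\Lambda|$ around $E_j$. The probability that $H_{\omega,Y}$ has at least two eigenvalues in the union of the windows is at most $C\ell^C|\Lambda|^{-2}$. For two eigenvalues in the same window this is Lemma \ref{lem:many}, and for different windows it is Corollary \ref{cor:wegner}. Since $H_{\omega,Y}$ has only $\ell^d$ eigenvalues, it follows that
\begin{equation*}
\E\,\ee^{-\sum_j\xi_{j,Y}(f_j)}=1-\sum_j\E\,\xi_{j,Y}(1-\ee^{-f_j})+O(\ell^C|\Lambda|^{-2})\;.
\end{equation*}
The sum on the right is $O(\ell^d/|\Lambda|)$. We multiply over the at most $|\Lambda|$ independent cubes and use \eqref{eq:blocks}:
\begin{equation*}
\lim_{L\to\infty}\E\,\ee^{-\sum_j\xi_j(f_j)}=\prod_j\exp\Big(-\rho(E_j)\int(1-\ee^{-f_j})\Big)\;.
\end{equation*}
This is the joint Laplace functional of independent Poisson processes. \qed

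\appendix

\section{Two probability estimates}

The first lemma is a crude version of the bounds in \cite{Minami,GV,BHS,CGK}. We include its short proof.

\begin{lemma}\label{lem:many}
For a torus $\Lambda$, $E\in\R$, $\delta>0$ and $m\ge1$,
\begin{equation*}
\mathbb P\big(\mathcal N_\Lambda([E-\delta,E+\delta])\ge m\big)\le\big(4\|\nu\|_\infty|\Lambda|^{m+1}\delta\big)^m\;.
\end{equation*}
\end{lemma}

\begin{proof}
Let the columns of $\Psi$ be $m$ orthonormal eigenvectors with eigenvalues in the interval. By the Cauchy--Binet formula, there is a set $Z$ of $m$ sites such that the corresponding square submatrix satisfies $|\det\Psi_Z|^2\ge|\Lambda|^{-m}$. Its singular values are at most one, so $\Psi_Z\Psi_Z^*\ge|\Lambda|^{-m}$.

Let $g$ be the $Z\times Z$ block of $G_\Lambda(E+\ii\delta)$. Since $\im G_\Lambda(E+\ii\delta)\ge\Psi\Psi^*/2\delta$, we have $\im g\ge|\Lambda|^{-m}/2\delta$, and hence $\|g^{-1}\|\le2\delta|\Lambda|^m$. By the Schur complement formula, $g^{-1}$ is $\operatorname{diag}(\omega_x)_{x\in Z}$ plus a matrix that depends only on the potential outside $Z$. So, conditionally on that potential, each $\omega_x$ with $x\in Z$ must lie in a fixed interval of length $4\delta|\Lambda|^m$. It remains to sum over the at most $|\Lambda|^m$ sets $Z$.
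\end{proof}

\begin{lemma}\label{lem:sub}
For a non-zero real polynomial $Q$ in finitely many $\omega_x$, there is $b>0$, depending only on $Q$, such that $\mathbb P(|Q|\le\tau)\le C\tau^b$ for all $\tau>0$.
\end{lemma}

\begin{proof}
We use induction on the number of variables, the case of a constant being clear. We may assume $\tau\le1$. Let $Q$ have degree $k\ge1$ in its last variable, with leading coefficient $Q_1$. If $|Q_1|>\tau^{1/2}$ and $|Q|\le\tau$, then the last variable lies within $\tau^{1/2k}$ of one of the $k$ complex roots. Hence
\begin{equation*}
\mathbb P(|Q|\le\tau)\le\mathbb P(|Q_1|\le\tau^{1/2})+2k\|\nu\|_\infty\tau^{1/2k}\;.\qedhere
\end{equation*}
\end{proof}

\end{document}
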